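\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newtheorem{thmI}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lm}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Id}{Id}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\G}{\Gamma}
\newcommand{\Gb}{\bar\Gamma}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\title[Lagrangian connected sums in higher dimensions]{Non-commutative bounding cochains and Lagrangian connected sums in higher dimensions}
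\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lagrangian embedding, connected sum, bounding cochain, Koszul algebra, free product, skew field}
\subjclass[2020]{53D12, 53D40 (Primary) 16S10, 16S37, 16K40 (Secondary)}

\begin{document}

\begin{abstract}
We prove that a relatively spin Lagrangian submanifold of dimension at least four is not Hamiltonian displaceable if its real cohomology ring is a non-trivial connected sum of Koszul algebras generated in odd degrees. The Lagrangian need not be monotone or unobstructed. It follows that non-trivial connected sums of products of surfaces of positive genus, odd spheres and compact Lie groups have no Lagrangian embedding in $\C^n$. The main case is that of odd dimension, where the parity argument of S.~Li is unavailable. For example, $T^5\#T^5\#T^5$ has a totally real embedding in $\C^5$ but no Lagrangian one.

The proof constructs a family of bounding cochains with non-commutative parameters. One obstruction survives for each sphere along which the sum is formed. Cyclic symmetry forces these obstructions to take the form of a conservation law on a directed graph. We show that imposing such a law on the parameters creates no further obstructions.
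\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A basic problem in symplectic topology is to decide which closed manifolds admit a Lagrangian embedding in $\C^n$. Holomorphic disks give strong restrictions when the manifold is aspherical~\cite{Fuk06,Iri}. Connected sums have proved harder to treat~\cite{EK,Smi}, and many of them do embed. For odd $n$, if $M_1$ and $M_2$ embed, then so does $M_1\#M_2\#(S^1\times S^{n-1})$~\cite{Pol}, and the flexibility results of~\cite{EEMS} give many more examples. For monotone Lagrangians, restrictions were found by Damian~\cite{Dam} and Evans-K\k{e}dra~\cite{EK}. Without monotonicity, the strongest results we know in higher dimensions are due to S.~Li. He shows that a closed spin Lagrangian in $\C^n$ with vanishing $\pi_2$ has non-zero Maslov class~\cite{Li1}, and that for \emph{even} $n$ no non-trivial spin connected sum of aspherical manifolds embeds~\cite{Li2}. The latter proof uses the fact that the homology of the based loop space lies in even degrees. When $n$ is odd, the sphere along which the sum is formed contributes a class of odd degree $n-2$. Disks of Maslov index $3-n$ give this class a differential, which might make the unit exact. Loops of this index and of positive action occur in the flexible embeddings of $S^1\times S^{n-1}$ constructed in~\cite{EEMS}.

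The present work rules out this possibility in every odd dimension $n\geq5$ for a class of summands that includes tori. The hypothesis concerns only the cohomology ring, so the summands need not be aspherical, and the ambient manifold can be any closed symplectic manifold.

Our starting point is an idea of Kosloff-Solomon~\cite{KS}. They allow the parameter of a family of bounding cochains to be non-commutative and require the curvature to be central. The obstructions then lie in cohomology twisted by the commutator with the family, and the twisting removes classes that would otherwise obstruct. They use one parameter, attached to the point class, in order to count disks. We attach a parameter to every class of positive degree, as in the non-commutative mirror construction of Cho-Hong-Lau~\cite{CHL}. The Koszul hypothesis removes the obstructions belonging to the individual summands, and one obstruction remains for each separating sphere. Rather than make it vanish, we impose it as a relation on the parameters.

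Three difficulties arise. First, the new relations must not create new obstructions. This is proved in Section~\ref{sec:free} by solving them in a skew field. Second, in dimension $n\geq 5$ there are disks of both positive and negative Maslov index, so the curvature cannot be separated from the obstructions by degree. It is controlled in Section~\ref{sec:curved}. Third, different spheres become obstructed at different energies. This is handled in Section~\ref{sec:odd} by enlarging the coefficient algebra in stages.

\subsection{Statement of the results}

\subsubsection{Koszul summands}
Let $H$ be a graded commutative $\R$-algebra that satisfies Poincar\'e duality in dimension $n$. Write $H=\R\cdot1\oplus V\oplus\R\cdot pt$, where $V$ is the part in degrees $1,\ldots,n-1$. The \textbf{connected sum} of such algebras $H_1,\ldots,H_k$ is
\[
\R\cdot1\oplus V_1\oplus\cdots\oplus V_k\oplus\R\cdot pt,
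\]
where $V_iV_j=0$ for $i\neq j$, and elements of $V_i$ multiply as in $H_i$. The cohomology of a connected sum of oriented manifolds has this form.

\begin{dfn}
We call $H$ \textbf{oddly Koszul} if it is generated by a graded subspace of dimension at least two that lies in odd degrees, and it is a Koszul algebra with respect to the grading that gives this subspace weight one.
\end{dfn}

Examples are exterior algebras on two or more odd generators, the cohomology rings of oriented surfaces of positive genus, and tensor products of these with each other and with the cohomology of odd spheres. See~\cite{PP} for background on Koszul algebras.

\subsubsection{Lagrangian intersections}
\begin{thmI}[Non-displaceability]\label{thm1}
Let $X$ be a closed symplectic manifold of dimension $2n\geq8$, and let $L\subset X$ be a closed connected relatively spin Lagrangian. Suppose $H^*(L;\R)$ is a connected sum of $k\geq2$ oddly Koszul algebras. Then $\varphi(L)\cap L\neq\emptyset$ for every Hamiltonian diffeomorphism $\varphi$ of $X$.
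\end{thmI}

\begin{rem}
The torus $T^n\subset\C^n$ shows that $k\geq2$ is needed. The parity condition is needed as well. For odd $n$, the ring $H^*(S^1\times S^{n-1};\R)$ is Koszul but has an even generator, and $T^n\#T^n\#(S^1\times S^{n-1})$ embeds in $\C^n$~\cite{Pol}.
\end{rem}

\subsubsection{Lagrangian embeddings}
\begin{thmI}[Non-existence of embeddings]\label{thm2}
Let $n\geq4$ and $k\geq2$. Let $M_1,\ldots,M_k$ be $n$-manifolds, each a product of odd-dimensional spheres, closed oriented surfaces of positive genus and compact connected Lie groups. Assume no $M_i$ is a rational homology sphere. Then $M_1\#\cdots\#M_k$ admits no Lagrangian embedding in $\C^n$.
\end{thmI}

\begin{rem}
Some cases follow from differential topology. By a theorem of Audin~\cite{Aud}, the connected sum of $k$ copies of $T^5$ has a totally real embedding in $\C^5$ exactly when its Kervaire semicharacteristic vanishes, that is, when $k$ is odd. So the first new case among tori is $T^5\#T^5\#T^5$. For even $n$, the proof below is short and is a cohomological version of Li's parity argument~\cite{Li2}. For odd $n$, we do not treat arbitrary aspherical summands.
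\end{rem}

\subsection{General notation}
Let $\Lambda_0$ be the ring of series $\sum a_iT^{\lambda_i}$ with $a_i\in\R$ and $0\leq\lambda_i\to\infty$, and let $\Lambda$ be its field of fractions. For a real vector space $\bar M$, let $M=\bar M\hot\Lambda_0$ be the module of such series with coefficients in $\bar M$, and let $M_\Lambda=M\otimes_{\Lambda_0}\Lambda$. A linear endomorphism of $M_\Lambda$ is \textbf{bounded} if it maps $M$ into $T^{-D}M$ for some $D$.

Algebras are associative and unital, and skew fields are $\R$-algebras. Brackets and derivations follow the Koszul sign rule. We write $*$ for the free product over $\R$, and $R\langle u\rangle$ for the result of freely adjoining variables $u$ to $R$. A \textbf{connected graded} algebra $B$ is non-negatively graded and finite dimensional in each degree, with $B_0=\R$. Its part of positive degree is $B^+$.

\section{Quotients of free products}\label{sec:free}

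\subsection{Preliminary lemmas}
Let $R$ be a $\Z_2$-graded algebra, and let $r_1,\ldots,r_p$ be homogeneous elements generating a two-sided ideal $I$. Following Anick~\cite{Ani}, we call them \textbf{strongly free} if $I$ has a graded complement $N$ such that
\[
\textstyle\bigoplus_{l=1}^pN\otimes R\longrightarrow I,\qquad (n_l\otimes f_l)_l\longmapsto\sum_l n_lr_lf_l,
\]
is bijective. The following is standard.

\begin{lm}\label{lm:shaf}
Suppose $r_1,\ldots,r_p$ are strongly free. Equip $Q=R\langle u_1,\ldots,u_p\rangle$ with the differential $dR=0$, $du_l=r_l$. Then the projection $Q\to R/I$ is a quasi-isomorphism.
\end{lm}
\begin{proof}
Cutting words at the first $u_l$ gives $Q=R\oplus\bigoplus_lRu_lQ$. Substituting $R=N\oplus\bigoplus_lNr_lR$ gives $Q=N\oplus\bigoplus_l(Nr_lQ\oplus Nu_lQ)$. The second summand is the kernel of the projection. As a complex, it is the tensor product of $N$, the acyclic complex spanned by the $u_l$ and $r_l$, and $Q$.
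\end{proof}

Let $B_1,\ldots,B_k$ be connected graded algebras with $k\geq2$, and let $R=B_1*\cdots*B_k$. Then $R^+$ is the direct sum of the spaces $B_{i_1}^+\otimes\cdots\otimes B_{i_p}^+$ with $i_h\neq i_{h+1}$. We refer to pure tensors as words, and to a factor in $B_i^+$ as a letter of type $i$.

\begin{lm}\label{lm:freecenter}
If $B_1$ and $B_2$ are infinite dimensional, then the center of $R$ is $\R$.
\end{lm}
\begin{proof}
Let $f\neq0$ be homogeneous of positive degree. For some $i\in\{1,2\}$, it has a non-zero component whose first letter is not of type $i$. Take a non-zero homogeneous $b\in B_i$ with $\deg b>\deg f$. Then $bf$ contains words of length at least two whose first letter has degree $\deg b$, and $fb$ does not.
\end{proof}

\subsection{Statement}
For $i\neq j$, let $\omega_{ij}\in R$ be a linear combination of words of degree $q$ that begin with type $i$ and end with type $j$. Put $\omega_{ii}=0$. Assume the directed graph with an edge $i\to j$ whenever $\omega_{ij}\neq0$ is strongly connected. Define
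\begin{equation}\label{eq:flow}
r_i=\sum_j(\omega_{ij}-\omega_{ji}),\qquad B=R/(r_1,\ldots,r_k).
\end{equation}
Note that $\sum_ir_i=0$.

\begin{prop}\label{prop:flow}
Suppose each $B_i$ embeds in a skew field $D_i$. Then the following hold.
\begin{enumerate}[label=(\alph*)]
\item The elements $r_1,\ldots,r_{k-1}$ are strongly free.
\item $B$ embeds in a skew field.
\item $B$ is free as a left and as a right $B_i$-module for every $i$.
\item The kernel of the sum map $\bigoplus_iBB_i^+\to B^+$ is a free left $B$-module.
\end{enumerate}
\end{prop}

The proof is given in Section~\ref{ssec:flowproof}. The closest results we know are those of Dicks~\cite{Dic} on one relation in a free algebra, and those of Adjan~\cite{Adj} on embedding monoids with cycle-free presentations in groups. As in Magnus's method for one-relator groups, we index copies of the generators by levels and solve for the highest level.

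\subsection{A solution in a skew field}
Let $A$ be the free product of $D_1,\ldots,D_k$ and the group algebra of the free group on symbols $g_i(p)$ for $1\leq i<k$ and $0\leq p<q$. Put $g_k(p)=1$. By Cohn's theory~\cite[Chapters 4 and 5]{Coh95}, $A$ is a free ideal ring and has a universal field of fractions $D\supset A$ with the following properties.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} A square matrix over $A$ that becomes invertible under some homomorphism to a skew field is invertible over $D$.
\item\label{F2} A homomorphism from $A$ to a ring that inverts all such matrices extends uniquely to $D$.
\item\label{F3} A homomorphism from $A$ to a skew field extends to a subring $O\subset D$ such that a square matrix over $O$ is invertible whenever its image is.
\end{enumerate}

Let $A_0\subset A$ be generated by the $D_i$ and the $g_i(p)^{\pm1}$ with $p\geq1$. To a word $b_1\cdots b_p$ of degree $q$, with types $i_1,\ldots,i_p$ and $q_h=\deg(b_1\cdots b_h)$, assign
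\[
b_1\,g_{i_1}(q_1)\,g_{i_2}(q_1)^{-1}\,b_2\cdots g_{i_{p-1}}(q_{p-1})\,g_{i_p}(q_{p-1})^{-1}\,b_p\in A_0.
\]
Let $C_{ij}\in A_0$ be the element assigned in this way to $\omega_{ij}$. Setting all $g_i(p)=1$ sends $C_{ij}$ to $\omega_{ij}\in D_1*\cdots*D_k$. So $C_{ij}\neq0$ if and only if $\omega_{ij}\neq0$. Let $a$ be the row vector with entries $a_i=g_i(0)^{-1}$, and put
\[
\Delta_j=a_j^{-1}\sum_ia_iC_{ij},\qquad M=\operatorname{diag}(\Delta_1,\ldots,\Delta_k)-C.
\]
Thus $aM=0$.

\begin{lm}\label{lm:minor}
Every principal submatrix of $M$ of size $k-1$ is invertible over $D$.
\end{lm}
\begin{proof}
Let $\rho$ be the omitted index. Choose distinct integers $w_i$ with $w_k=0$, such that $w_i<w_j$ whenever the directed distance from $\rho$ to $i$ is less than that from $\rho$ to $j$. Map $A$ to the Laurent series field $D((t))$ by fixing $A_0$ and sending $a_i$ to $t^{w_i}$. For $j\neq\rho$, let $j^-$ minimize $w_i$ among the $i$ with $C_{ij}\neq0$. Then $w_{j^-}<w_j$. Multiply row $i$ by $t^{w_i}$ and column $j$ by $t^{-w_{j^-}}$. The entries of column $j$ become power series with constant term $C_{j^-j}$ in row $j$, $-C_{j^-j}$ in row $j^-$, and zero elsewhere. If the indices are ordered by $w$, the constant terms of the submatrix form a triangular matrix with non-zero diagonal. Now apply~\ref{F1}.
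\end{proof}

Since $aM=0$, it follows that there is a unique column vector $c$ over $D$ with $Mc=0$ and $c_k=1$. All its entries are non-zero, again by Lemma~\ref{lm:minor}.

\begin{lm}\label{lm:shift}
There is an automorphism $\tau$ of $D$ that fixes each $D_i$ and satisfies $\tau g_i(p)=g_i(p+1)$ for $p<q-1$ and $\tau g_i(q-1)=c_i$.
\end{lm}
\begin{proof}
Let $A'$ be obtained from $A_0$ by freely adjoining invertible elements $c_1',\ldots,c_{k-1}'$, put $c'_k=1$, and let $D'$ be its universal field of fractions. Shifting levels gives an isomorphism $D\to D'$ with $g_i(q-1)\mapsto c_i'$. So it suffices to find an isomorphism $D'\to D$ that fixes $A_0$ and sends $c'$ to $c$.

Put $\Delta_i'=(Cc')_i(c_i')^{-1}$ and $M'=\operatorname{diag}(\Delta')-C$. By the preceding argument with left and right interchanged, the principal submatrices of $M'$ of size $k-1$ are invertible. So there is a unique row vector $a'$ with $a'M'=0$ and $a_k'=1$, and its entries are non-zero. The homomorphism $A\to D'$ that fixes $A_0$ and sends $a$ to $a'$ takes $M$ to $M'$. Let $O$ be as in~\ref{F3}. Then the $c_i$ lie in $O$ and map to $c_i'$, so they are invertible in $O$. Thus $c'\mapsto c$ defines a homomorphism $A'\to O$ whose composition with $O\to D'$ is the inclusion. It therefore inverts every matrix over $A'$ that is invertible over $D'$, and by~\ref{F2} it extends to $D'\to D$. The extension takes $M'$ to $M$, hence $a'$ to $a$. So it is surjective.
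\end{proof}

Let $\cE=D[t^{\pm1};\tau]$ be the skew Laurent polynomial ring with $tx=\tau(x)t$, graded by the power of $t$. It is an Ore domain, so it embeds in a skew field. Write $g_i=g_i(0)$. Define a graded homomorphism $\phi:R\to\cE$ by
\[
\phi(b)=g_i^{-1}\,b\,t^{\deg b}\,g_i,\qquad b\in B_i.
\]
It is injective on each $B_i$. We have $\phi(\omega_{ij})=a_iC_{ij}c_jt^q$, and therefore
\begin{equation}\label{eq:phir}
\phi(r_i)=-a_i(Mc)_i\,t^q=0.
\end{equation}
Let $K=\ker\phi$ and $B'=\phi(R)$. Let $\cL$ be the matrix over $B'$ with entries $\cL_{ij}=-a_iM_{ij}c_jt^q$. Explicitly,
\[
\cL_{ij}=\phi(\omega_{ij})\quad(i\neq j),\qquad \cL_{ii}=-\sum_j\phi(\omega_{ij})=-\sum_j\phi(\omega_{ji}).
\]
Its rows and columns sum to zero, and its $j$th column has entries in $B'B_j^+$. By Lemma~\ref{lm:minor}, deleting any one row and any one column leaves a matrix that is invertible over $\cE$.

\subsection{Derivations}
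Let $\bigoplus_{j=1}^k\cE\xi_j\cE$ be the free $\cE$-bimodule on symbols $\xi_j$. Let $\nabla$ be the derivation from $R$ to this bimodule given by
\[
\nabla b=\phi(b)\xi_j-\xi_j\phi(b),\qquad b\in B_j.
\]
It takes values in $\bigoplus_jB'\xi_jB'$. The \textbf{left degree} of a term $x\xi_jy$ is $\deg x$. For $f\in R$ of positive degree, let $f^{(j)}$ be the part of $f$ that ends with type $j$. Then $\nabla f$ has left degrees between $0$ and $\deg f$, and its part of left degree $\deg f$ is $\sum_j\phi(f^{(j)})\xi_j$. In particular, the parts of $\nabla r_l$ of left degrees $q$ and $0$ are respectively
\begin{equation}\label{eq:extreme}
\sum_j\cL_{lj}\xi_j\qquad\text{and}\qquad\sum_j\xi_j\cL_{jl}.
\end{equation}

\begin{lm}\label{lm:tangent}
If $f\in K$, then $\nabla f\in\sum_{l<k}\cE(\nabla r_l)\cE$.
\end{lm}
\begin{proof}
Replacing every $\xi_j$ by $\xi_j-\xi_k$ changes $\nabla$ by an inner derivation, which vanishes on $K$. So we may set $\xi_k=0$. Let $\mathcal Q$ be the quotient of $\bigoplus_{j<k}\cE\xi_j\cE$ by the sub-bimodule generated by the $\nabla r_l$, and form the square-zero extension $\cE\oplus\mathcal Q$. Put $\tilde g_i=g_i(1+\xi_i)$ and $\tilde g_i(p)=t^p\tilde g_it^{-p}$. By~\ref{F2}, there is a homomorphism $\chi:D\to\cE\oplus\mathcal Q$ that fixes the $D_i$ and sends $g_i(p)$ to $\tilde g_i(p)$ for $p<q$.

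The homomorphism $\phi+\nabla:R\to\cE\oplus\mathcal Q$ is given by the formula for $\phi$ with $\tilde g_i$ in place of $g_i$, and it kills the $r_l$. As in~\eqref{eq:phir}, this says $\chi(M)\tilde g(q)=0$. By Lemma~\ref{lm:minor}, it follows that $\tilde g(q)=\chi(c)$. So $\chi\circ\tau$ and $t\chi t^{-1}$ agree on $A$, and hence on $D$. Thus $\chi$ extends to $\cE$ with $\chi(t)=t$, and $\chi\circ\phi=\phi+\nabla$. Therefore $\nabla f$ vanishes in $\mathcal Q$.
\end{proof}

\begin{lm}\label{lm:pure}
If $f\in K$, then $\nabla f\in\sum_{l<k}B'(\nabla r_l)B'$.
\end{lm}
\begin{proof}
Write $\nabla f=\sum_{l<k}\kappa_l\cdot\nabla r_l$ with $\kappa_l\in\cE\otimes_\R\cE$, where $(x\otimes y)\cdot\zeta=x\zeta y$. Let $\kappa_{l,p}$ be the part of $\kappa_l$ whose first factor has degree $p$. Only finitely many are non-zero.

We show by increasing induction on $p$ that $\kappa_{l,p}\in B'\otimes\cE$. By~\eqref{eq:extreme}, the coefficient of $\xi_j$ in the part of $\nabla f$ of left degree $p$ is $\sum_l(1\otimes\cL_{jl})\kappa_{l,p}$ plus contributions of the $\kappa_{l,p'}$ with $p'<p$. These contributions lie in $B'\otimes\cE$, and so does the coefficient itself. The matrix $(\cL_{jl})_{j,l<k}$ is invertible and acts on the second factor, so $\kappa_{l,p}\in B'\otimes\cE$. In the same way, decreasing induction and the first expression in~\eqref{eq:extreme} give $\kappa_{l,p}\in\cE\otimes B'$. The intersection of these two subspaces is $B'\otimes B'$.
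\end{proof}

\begin{lm}\label{lm:free}
$B'$ is free as a right $B_i$-module for every $i$.
\end{lm}
\begin{proof}
Choose homogeneous $y_\alpha\in R$ that map to a basis of $B'/B'B_i^+$. Their images generate $B'$ as a right $B_i$-module. Suppose $f=\sum y_\alpha b_\alpha\in K$ with $b_\alpha\in B_i$ not all zero. Let $p$ be the largest degree of a $y_\alpha$ with $b_\alpha\neq0$. Since $\phi$ is injective on $B_i$, we have $p>0$.

Write $\nabla f=\sum\kappa_l\cdot\nabla r_l$ with $\kappa_l\in B'\otimes B'$ by Lemma~\ref{lm:pure}, and set $\xi_i=0$. Then $\nabla f=\sum(\nabla y_\alpha)\phi(b_\alpha)$ has left degree at most $p$. Since $(\cL_{lj})_{l<k,\,j\neq i}$ is invertible, $\kappa_{l,p'}=0$ for $p'>p-q$. So the parts of left degree $p$ give
\[
\sum_{\deg y_\alpha=p}\ \sum_{j\neq i}\phi(y_\alpha^{(j)})\,\xi_j\,\phi(b_\alpha)=\sum_l\kappa_{l,p-q}\cdot\sum_{j\neq i}\cL_{lj}\xi_j.
\]
Set all the remaining $\xi_j$ equal, and reduce the left factor modulo $B'B_i^+$. The right side vanishes because $\sum_{j\neq i}\cL_{lj}=-\cL_{li}\in B'B_i^+$. The left side becomes $\sum[y_\alpha]\otimes\phi(b_\alpha)$, which is non-zero. This is a contradiction.
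\end{proof}

\subsection{Proof of Proposition~\ref{prop:flow}}\label{ssec:flowproof}
We have $R^+=\bigoplus_iR\otimes_{B_i}B_i^+$, and $R$ is free over each $B_i$. So Lemma~\ref{lm:free} gives
\[
\Tor_1^R(K,\R)=\Tor_2^R(B',\R)=\bigoplus_i\Tor_1^{B_i}(B',B_i^+)=0.
\]
Hence $K$ is a free graded right $R$-module. Similarly,
\[
K/KR^+=\Tor_1^R(B',\R)=\ker\Big(\bigoplus_jB'B_j^+\to B'\Big),
\]
where the class of $f$ corresponds to $(\phi(f^{(j)}))_j$. By Lemma~\ref{lm:pure} and~\eqref{eq:extreme}, this vector is a left $B'$-linear combination of the first $k-1$ rows of $\cL$. These rows are independent and correspond to $r_1,\ldots,r_{k-1}$. So if $N\subset R$ is a graded complement to $K$, the elements $nr_l$, with $l<k$ and $n$ in a homogeneous basis of $N$, form a basis of the right $R$-module $K$. Thus $K=(r_1,\ldots,r_k)$ and $B=B'$. This proves (a), (b), (d) and the right-hand half of (c). The left-hand half follows by passing to opposite algebras. \qed

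\subsection{The center}
\begin{dfn}
A connected graded algebra is \textbf{admissible} if it embeds in a skew field and is free as a left module over a graded subalgebra $U$ such that $\Hom_U(\R,\cdot)$ and $\Ext_U^1(\R,\cdot)$ vanish on free modules.
\end{dfn}

An admissible algebra is a graded domain different from $\R$, so it is infinite dimensional.

\begin{cor}\label{cor:adm}
If $B_1,\ldots,B_k$ are admissible, then the algebra $B$ of~\eqref{eq:flow} is admissible and has center $\R$.
\end{cor}
\begin{proof}
Admissibility follows from Proposition~\ref{prop:flow}(b),(c). Let $U\subset B_1$ be as in the definition, and let $\mathcal N$ be the kernel of the sum of the augmentations $\bigoplus_iB/BB_i^+\to\R$. The snake lemma and Proposition~\ref{prop:flow}(d) give an exact sequence of left $B$-modules
\[
0\longrightarrow\mathcal F\longrightarrow B^{k-1}\longrightarrow\mathcal N\longrightarrow0
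\]
with $\mathcal F$ free. Since $B$ is free over $U$, it follows that $\Hom_U(\R,\mathcal N)=0$. Let $Y$ be the part of $B/BB_1^+$ of positive degree. It is a submodule of $\mathcal N$, so no non-zero element of $Y$ is killed by $U^+$.

Let $f\in B$ be central and homogeneous. Filter the $B_1$-bimodule $B/B_1$ by the sub-bimodules $(B/B_1)\cdot(B_1)_{\geq j}$. By Proposition~\ref{prop:flow}(c), the $j$th quotient is $Y\otimes(B_1)_j$. For $b\in U^+$, the identity $bf=fb$ shows that $b$ kills the leading term of the class of $f$. So this class is zero and $f\in B_1$. Likewise $f\in B_2$. The homomorphism $B\to B_1$ that kills $B_i^+$ for $i\neq1$ shows that $B_1\cap B_2=\R$.
\end{proof}

\section{Curved algebras}\label{sec:curved}

\subsection{Definitions}
\begin{dfn}
A \textbf{curved algebra} consists of a $\Z_2$-graded $\Lambda_0$-algebra $\G=\Gb\hot\Lambda_0$, an odd derivation $d$ and an even element $z$ such that
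\[
d^2=[z,\cdot\,],\qquad dz=0.
\]
We require that for some $\delta>0$, called a \textbf{gap}, $z\in T^\delta\G$ and the product and $d$ agree modulo $T^\delta$ with the linear extensions of a product and a differential $\bar d$ on $\Gb$.

A \textbf{contraction} is a pair consisting of an odd element $\beta\in\G_\Lambda$ and a bounded even derivation $\theta$ of $\G_\Lambda$ such that
\begin{equation}\label{eq:contr}
d\beta+\theta z=1,\qquad[d,\theta]=[\beta,\cdot\,].
\end{equation}
\end{dfn}

For odd $\gamma\in T^\delta\G$, the \textbf{twist} by $\gamma$ is the curved algebra with
\[
d'=d+[\gamma,\cdot\,],\qquad z'=z+d\gamma+\gamma^2.
\]
It has the same $\bar d$ and the same gap. If $(\beta,\theta)$ is a contraction, direct substitution shows that $(\beta-\theta\gamma,\theta)$ is a contraction of the twist.

\subsection{Non-existence of contractions}
\begin{lm}\label{lm:approx}
Let $M=\bar M\hot\Lambda_0$ carry an odd operator $d$ that agrees modulo $T^\delta$ with a differential $\bar d$ on $\bar M$. Let $0\leq\kappa\leq\lambda\leq\infty$, where $T^\infty=0$, and suppose $d^2M\subset T^\lambda M$. Let $x\in T^\kappa M$ satisfy $dx\in T^\lambda M$. If $\bar d$ has no cohomology in the parity of $x$, then $x\in d(T^\kappa M)+T^\lambda M$.
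\end{lm}
\begin{proof}
The coefficients of $x$ at exponents below $\min(\kappa+\delta,\lambda)$ are $\bar d$-cycles, and so they are boundaries. Subtracting $d$ of the corresponding sum of primitives replaces $\kappa$ by $\min(\kappa+\delta,\lambda)$ and preserves the hypotheses. Iterate.
\end{proof}

\begin{prop}\label{prop:nocontr}
Let $(\G,d,z)$ be a curved algebra, and let $J=\bar J\hot\Lambda_0$ be an ideal with $dJ\subset J$. Assume the closure of $J^2$ has the form $J_2=\bar J_2\hot\Lambda_0$. Suppose that
\begin{enumerate}
\item the algebra $B=H(\Gb/\bar J,\bar d)$ is non-zero and even, and has center $\R$;
\item the complex $\bar J/\bar J_2$ has no even cohomology.
\end{enumerate}
Then $(\G,d,z)$ has no contraction.
\end{prop}
\begin{proof}
We first twist so that $z\in\Lambda_0+J$. Work in $\G/J$, and suppose $z=z_0+T^\lambda z'$ with $z_0\in\Lambda_0$ and $\lambda\geq\delta$. Then $dz'=0$, so the coefficients $z'_\kappa$ of $z'$ at exponents $\kappa<\delta$ are $\bar d$-cycles. Let $a$ be an even $\bar d$-cycle. Applying Lemma~\ref{lm:approx} to $da$, we find $\tilde a\equiv a\pmod{T^\delta}$ with $d\tilde a=T^\lambda e$ for some $e$. Then $de=[z',\tilde a]$, so each $[z'_\kappa,a]$ is $\bar d$-exact. Thus the class of $z'_\kappa$ is central in $B$, and $z_\kappa'+\bar d\gamma_\kappa\in\R$ for some $\gamma_\kappa$. Twisting by a lift of $\sum_\kappa T^{\lambda+\kappa}\gamma_\kappa$ replaces $\lambda$ by $\lambda+\delta$. The successive twists converge, which proves the claim.

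Now $z-z_0\in J$, so $d^2=0$ on $J/J_2$ and on $\G/J$. Lemma~\ref{lm:approx} applied to $J/J_2$ gives
\[
z=z_0+d\gamma+j,\qquad\gamma\in J,\quad j\in J_2.
\]
Suppose $(\beta,\theta)$ is a contraction. Since $\theta$ is bounded, $\theta j\in J_\Lambda$. By~\eqref{eq:contr}, we have $\theta d\gamma=d\theta\gamma-[\beta,\gamma]$, so
\[
1=d\beta+\theta z\equiv d(\beta+\theta\gamma)\pmod{J_\Lambda}.
\]
Hence $T^D=dx$ for some $D\geq0$ and some odd $x\in\G/J$. By Lemma~\ref{lm:approx}, we can write $x=dx'+T^De$. Then $de=1$, so the unit of $B$ vanishes. This is a contradiction.
\end{proof}

\section{Fukaya \texorpdfstring{$A_\infty$}{A-infinity} algebras}\label{sec:fukaya}

\subsection{Background}
Let $L$ be a closed connected relatively spin Lagrangian in a closed symplectic manifold, and let $H=H^*(L;\R)$. We set the Maslov index variable equal to $1$. Since $L$ is oriented, a $\Z_2$-grading remains.

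\begin{thm}[\cite{Fuk10,FOOO}]\label{thm:input}
There exist a discrete submonoid $G\subset\R_{\geq0}$ and operations $\m_j=\sum_{\lambda\in G}T^\lambda\m_{j,\lambda}$ on $H\otimes\Lambda_0$, for $j\geq0$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item They define a curved $A_\infty$ algebra with strict unit $1$. Moreover, $\m_{0,0}=\m_{1,0}=0$, and $\m_{2,0}$ is the cup product with the usual sign.
\item For $j\geq1$, the operation $\m_j$ is cyclic with respect to the Poincar\'e pairing.
\item If $L$ is Hamiltonian displaceable, then for some $D$ the endomorphism $T^D\Id$ of the diagonal bimodule is null-homotopic over $\Lambda_0$.
\end{enumerate}
\end{thm}

Parts (a) and (b) are~\cite[Theorem 1.1]{Fuk10}. Part (c) is the Hamiltonian invariance of the Floer bimodule~\cite[Theorem F and Chapter 5]{FOOO}, applied to $L$ and a disjoint image of $L$. See also~\cite{Cho}. That invariance holds before any bounding cochain is chosen, with homotopies that lose a bounded amount of energy. Property (c) depends only on the homotopy type of the filtered $A_\infty$ algebra. Following the usual practice, we identify the de Rham model of~\cite{Fuk10} with the model of~\cite{FOOO} up to homotopy equivalence. Theorem~\ref{thm:input} is the only analytic input to this paper.

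\subsection{The universal family}
Choose a homogeneous basis $1,\{e_a\},pt$ of $H$. Let $c,\{y_a\},s$ be non-commuting variables, each of parity opposite to that of the corresponding class. Let
\[
\bar F=\R\langle y_a,s\rangle,\qquad F=\bar F\hot\Lambda_0.
\]
Equip $\bar F$ with the quadratic differential $\bar d$ dual to the product on $H^{>0}$. This is the cobar construction $\Omega H$.

Let $\lambda_1$ be the least positive element of $G$, or $1$ if there is none. Fix $0<\epsilon<\lambda_1/3$ outside the $\Q$-span of $G$, and fix a $\Q$-linear map $\ell:\R\to\Q$ with $\ell(G)=0$ and $\ell(\epsilon)=1$. Define the \textbf{weight} of $T^\lambda$ times a word of length $p$ to be $p-\ell(\lambda)$.

\begin{prop}\label{prop:family}
There is a curved algebra $(F,d,z)$ with gap $\epsilon$ and residue $\Omega H$, such that $d$ has weight $1$ and $z$ has weight $2$. If $n$ is odd, then $ds=\bar ds$. If $L$ is displaceable, then $(F,d,z)$ has a contraction.
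\end{prop}
\begin{proof}
Let $b=c\cdot1+\sum y_ae_a+s\cdot pt$. The Maurer-Cartan equation $Qb+\sum_j\m_j(b,\ldots,b)=0$ defines an odd derivation $Q$ of the power series algebra $\Lambda_0\langle\!\langle c,y_a,s\rangle\!\rangle$, and the $A_\infty$ relations say that $Q^2=0$. After changing the sign of $c$ if necessary, strict unitality says that
\[
Qc=c^2-\tilde z,\qquad Qf=\tilde df+[c,f]\quad\text{for $f$ free of $c$},
\]
where $\tilde z$ and $\tilde df$ are free of $c$. Then $Q^2=0$ is equivalent to $\tilde d^2=[\tilde z,\cdot\,]$ and $\tilde d\tilde z=0$.

Substitute $T^\epsilon y_a$ and $T^\epsilon s$ for $y_a$ and $s$, and put $d=T^{-\epsilon}\tilde d$ and $z=T^{-2\epsilon}\tilde z$. The operation $\m_{j,\lambda}$ contributes words of length $j$ with coefficient $T^{\lambda+(j-2)\epsilon}$ to $dy_a$, $ds$ and $z$. The exponent is zero for the cup product and at least $\epsilon$ otherwise. This proves the first assertion.

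The series $\tilde ds$ records the numbers $\langle\m_j(\ldots),1\rangle$. By cyclicity and unitality, they vanish for $j\neq0,2$ and are given by the Poincar\'e pairing for $j=2$. For odd $n$, the term with $j=0$ vanishes by parity. So $ds=\bar ds$.

Hochschild cochains are continuous derivations of the power series algebra, with differential $[Q,\cdot\,]$. The unit is $\pm\partial/\partial c$. A cochain is normalized if its values on the variables are free of $c$. Suppose $L$ is displaceable. Insert $b$ on both sides of the homotopy of Theorem~\ref{thm:input}(c), and apply the result to the cocycle $1$. This shows that $T^D\partial/\partial c$ is a Hochschild coboundary.

The primitive can be taken normalized, because the quotient by the normalized cochains is acyclic. Indeed, at energy zero, filtering by the number of inputs reduces this to the classical statement for the unital algebra $H$. The energy zero complex is the dual of a complex of vector spaces, so it has a contracting homotopy that is a transpose, and this extends to coefficients in $\Lambda_0$. The rest of the differential is divisible by $T^{\lambda_1}$, so the homotopy can be corrected by a geometric series.

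Thus $[Q,h]=T^D\partial/\partial c$ with $h$ even and normalized. Put $\tilde\beta=h(c)$, and let $\tilde\theta$ be the restriction of $h$ to series free of $c$. Evaluating on $c$ and on the other variables gives
\[
\tilde d\tilde\beta+\tilde\theta\tilde z=T^D,\qquad[\tilde d,\tilde\theta]=[\tilde\beta,\cdot\,].
\]
After the substitution above, all the series converge in $F_\Lambda$. So $\beta=T^{\epsilon-D}\tilde\beta$ and $\theta=T^{2\epsilon-D}\tilde\theta$ form a contraction.
\end{proof}

\begin{rem}
In the language of~\cite{KS}, the element $b|_{c=0}$ is a non-commutative family of bounding cochains over any differential graded quotient of $F$ in which $z$ is central. The variable $s$ is its point-like parameter, and it is odd when $n$ is even.
\end{rem}

\subsection{The residue algebra of a connected sum}\label{ssec:residue}
From now on, $H$ is the connected sum of oddly Koszul algebras $H_1,\ldots,H_k$ with $k\geq2$. Take $\{e_a\}$ to be a union of bases of the $V_i$, homogeneous for both the degree and the Koszul grading. Let $\bar F_i\subset\bar F$ be generated by the variables belonging to $V_i$. Then $\bar d$ preserves $\bar F_i$, and
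\[
\bar ds=\mu:=\mu_1+\cdots+\mu_k,\qquad\bar d\mu_i=0,
\]
where $\mu_i\in\bar F_i$ is the quadratic element dual to the Poincar\'e pairing of $V_i$. Put $\Pi_i=\bar F_i/(\mu_i)$.

We can choose the basis of $V_i$ so that some generator of $H_i$ pairs non-trivially with exactly one basis element. The two are distinct because an odd class has square zero. Let $y_i$ and $y_i'$ be the corresponding variables. Call a word in the $y_a$ \textbf{normal} if it contains none of the words $y_iy_i'$.

\begin{lm}\label{lm:basis}
Let $\mathcal M$ be any basis of the span of $\mu_1,\ldots,\mu_k$. The products $n_0t_1n_1\cdots t_pn_p$, with $n_h$ normal and $t_h\in\mathcal M\cup\{s\}$, form a basis of $\bar F$.
\end{lm}
\begin{proof}
We may assume $\mathcal M=\{\mu_1,\ldots,\mu_k\}$. Use a lexicographic order in which $y_i$ is the largest variable of $\bar F_i$. Then $\mu_i$ has leading word $y_iy_i'$. These words do not overlap with themselves or with each other. So every word is the leading word of exactly one of the given products.
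\end{proof}

\begin{lm}\label{lm:U}
The cohomology $U_i$ of $(\Pi_i,\bar d)$ is even. Graded by word length, it is an admissible algebra generated in degree one.
\end{lm}
\begin{proof}
Since $H_i$ is Koszul, the cohomology of $\Omega H_i=\bar F_i\langle s\rangle$ is the quadratic dual of $H_i$. It is generated by the variables dual to the generators of $H_i$, which are even.

The projection $\Omega H_i\to\Pi_i$ is a quasi-isomorphism. Indeed, the Koszul grading splits both sides into finite dimensional complexes. Filter them by length, counting $s$ as two letters. The part of the differential that preserves length is $s\mapsto\mu_i$, and $\mu_i$ is strongly free by Lemma~\ref{lm:basis}. So Lemma~\ref{lm:shaf} applies.

As $H_i$ is a quotient of an exterior algebra, its quadratic dual $U_i$ is the enveloping algebra of a Lie algebra. So $U_i$ embeds in a skew field~\cite{Coh61}. The Koszul complex is a finite free resolution of $\R$ over $U_i$, and Poincar\'e duality identifies its dual with a shifted Koszul complex. Hence $\Ext^j_{U_i}(\R,\cdot)$ vanishes on free modules unless $j$ is the top Koszul weight of $H_i$. That weight is at least two, since $H_i$ has at least two generators.
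\end{proof}

\begin{prop}\label{prop:even}
If $n$ is even, then $(F,d,z)$ has no contraction.
\end{prop}
\begin{proof}
Filter $\Omega H$ by powers of the ideal $(\mu_1,\ldots,\mu_k,s)$. The filtration is finite in each word length. By Lemma~\ref{lm:basis}, the associated graded algebra is $(\Pi_1*\cdots*\Pi_k)\langle u_1,\ldots,u_k,s\rangle$, where $u_i$ is the class of $\mu_i$ and $\bar ds=\sum u_i$. Its cohomology is $(U_1*\cdots*U_k)\langle u_1,\ldots,u_{k-1}\rangle$. This is even because the $u_i$ are even, so it is the associated graded algebra of the cohomology of $\Omega H$. It has center $\R$ by Lemma~\ref{lm:freecenter}. So the cohomology of $\Omega H$ is even with center $\R$, and we apply Proposition~\ref{prop:nocontr} with $J=0$.
\end{proof}

\section{Obstruction theory in odd dimensions}\label{sec:odd}
Throughout this section $n$ is odd, so the $\mu_i$ are odd. Our goal is the following.

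\begin{prop}\label{prop:odd}
If $n$ is odd, then $(F,d,z)$ has no contraction.
\end{prop}

We will enlarge $F$ by dividing the elements $\mu_i$ by powers of $T$, until Proposition~\ref{prop:nocontr} applies. The proof is completed in Section~\ref{ssec:oddproof}.

\subs\relax
\subsection{The superpotential}
Poincar\'e duality pairs odd classes with even ones. So we may name the variables of $\bar F_i$ as even variables $x_a$ and odd variables $v_a$ in such a way that $\mu_i=\sum_a[x_a,v_a]$. For $S\subset\{1,\ldots,k\}$, put $\mu_S=\sum_{i\in S}\mu_i$, and write $y\in S$ if $y$ is a variable of $\bar F_i$ for some $i\in S$.

We recall the calculus of cyclic words~\cite{Kon,VdB}. For a word $f$ and a variable $y$, the cyclic derivative $\partial_yf$ is the sum, over the occurrences of $y$, of the word obtained by rotating that occurrence to the front with the Koszul sign and deleting it. Let $X_f$ be the derivation of parity $|f|+1$ given by
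\[
X_fv_a=\partial_{x_a}f,\qquad X_fx_a=(-1)^{|f|}\partial_{v_a}f,\qquad X_fs=0.
\]
Then
\begin{equation}\label{eq:necklace}
[X_f,X_g]=X_{X_fg},\qquad X_f\mu_S=r_S(f):=\sum_{y\in S}[y,\partial_yf].
\end{equation}
The first identity is the Jacobi identity for the necklace bracket, and the second is immediate. Also $\sum_y[y,\partial_yf]=0$ when the sum runs over all variables including $s$. Let $\mu\partial_s$ be the derivation that sends $s$ to $\mu$ and the other variables to zero. It commutes with $X_f$ if $f$ is free of $s$.

\begin{lm}\label{lm:W}
There is an even $W\in F$ of weight $3$ with $d=X_W+\mu\partial_s$.
\end{lm}
\begin{proof}
By Proposition~\ref{prop:family}, we have $ds=\mu$. So $d^2s=[z,s]$ reads
\[
\sum_a[x_a,dv_a]+\sum_a[v_a,dx_a]+[s,z]=0.
\]
That is, $w=\sum x_a\,dv_a+\sum v_a\,dx_a+sz$ is invariant under signed rotation of words. Let $W$ be obtained from $w$ by dividing the words of length $p$ by $p$. Then $\partial_{x_a}W=dv_a$ and $\partial_{v_a}W=dx_a$.
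\end{proof}

\subsection{Enlarging the coefficients}
\begin{dfn}
A \textbf{hierarchy} is a sequence of partitions $\cP_0,\ldots,\cP_m$ of $\{1,\ldots,k\}$ together with numbers $0<E_0<\cdots<E_m$. Here $\cP_0$ is the partition into singletons, and each partition is strictly coarser than the preceding one.
\end{dfn}

For $1\leq j\leq m$ and each block of $\cP_j$, choose all but one of the blocks of $\cP_{j-1}$ that it contains. Call the chosen sets $S$ \textbf{inner}, and put $E_S=E_j$. Call the blocks $P$ of $\cP_m$ \textbf{outer}, and put $E_P=E_m$. The $\mu_S$ with $S$ inner or outer form a basis of the span of the $\mu_i$. Put
\[
u_S=T^{-E_S}\mu_S,\qquad\sigma=T^{-E_m}s.
\]
A \textbf{basic word} is a product $n_0t_1n_1\cdots t_pn_p$, with $n_h$ normal and each $t_h$ equal to $\sigma$ or to some $u_S$. By Lemma~\ref{lm:basis}, the basic words form a basis of $\Lambda\otimes\bar F$. Let $\G$ be the completion of their $\Lambda_0$-span. Since $\mu_i\in T^{E_0}\G$, this is an algebra whose product agrees modulo $T^{E_0}$ with that of
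\[
\Gb=\Gb^\circ\langle u_P,\sigma\rangle_{P\text{ outer}},\qquad
\Gb^\circ=\mathop{*}_{P\text{ outer}}\Gb_P,\qquad
\Gb_P=\Big(\mathop{*}_{i\in P}\Pi_i\Big)\langle u_S\rangle_{S\subset P\text{ inner}}.
\]
Let $J\subset\G$ be the closed ideal generated by $\sigma$ and the $u_P$ with $P$ outer. It is topologically spanned by the basic words containing one of these factors, and the closure of $J^2$ is spanned by those containing at least two. Thus $\G/J=\Gb^\circ\hot\Lambda_0$.

The algebra $\G$ is topologically generated by finitely many elements. So any derivation from $\Lambda\otimes\bar F$ to $\G_\Lambda$ extends uniquely to a bounded derivation of $\G_\Lambda$. If the extension preserves $\G$, it agrees with its reduction modulo some $T^\delta$. The map $f\mapsto X_f$ and the identities~\eqref{eq:necklace} extend to $\G_\Lambda$ by the next lemma.

\begin{lm}\label{lm:loss}
If $f\in\G$, then $X_f\G\subset T^{-E_m}\G$.
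\end{lm}
\begin{proof}
We may take $f$ to be a basic word, and it suffices to check on generators. A cyclic derivative breaks up at most one factor $u_S$, so $\partial_yf\in T^{-E_m}\G$. Next, $X_fu_S=T^{-E_S}r_S(f)$. A factor $y\in S$ of $f$ contributes a term $\pm[y,g]$ to $r_S(f)$, and a factor $u_{S'}$ contributes a term $\pm T^{-E_{S'}}[\mu_{S\cap S'},g]$, where $g\in\G$. The set $S\cap S'$ is empty, $S$ or $S'$. In each case, the contribution to $X_fu_S$ lies in $T^{-E_m}\G$.
\end{proof}

Say that a variable $y\in P$ has \textbf{type} $P$, for $P$ outer, and give $s$ a type of its own. For a word $f$, let $\cyc_{PQ}f$ be the sum of the signed rotations of $f$ that begin with type $P$ and end with type $Q\neq P$. Let $\cyc f$ be the sum over all such pairs of types. Each $u_S$ involves only one type, so these operators preserve $\G$ and $J$. For $P$ outer, the definition of $r_P$ gives
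\begin{equation}\label{eq:kirchhoff}
r_P(f)=\sum_{Q\neq P}(\cyc_{PQ}f-\cyc_{QP}f).
\end{equation}
Every coefficient of the image of $\cyc f$ in $\G/J$ is a sum of alternating tensors in the augmentation ideals of the $\Gb_P$, with different first and last types. It is invariant under signed rotation of the tensor factors. We decompose it by \textbf{pattern}, that is, by the sequence of types up to rotation.

\begin{dfn}
A \textbf{model} consists of a hierarchy, a curved algebra $(\G,d,z)$ on the associated algebra $\G$, and an even $W\in\G$ of weight $3$, with the following properties.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $d=X_W+\mu\partial_s$.
\item\label{M2} For $P$ outer, $\bar d$ preserves $\Gb_P$ and its augmentation ideal, and $\bar du_P=0$.
\item\label{M3} For $P$ outer, $B_P=H(\Gb_P,\bar d)$ is even. Graded by weight, it is an admissible algebra. If $P$ is not a singleton, then $B_P$ has center $\R$.
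\item\label{M4} There is a contraction.
\end{enumerate}
\end{dfn}

In a model with gap $\delta$, equation~\eqref{eq:necklace} and~\ref{M2} give
\begin{equation}\label{eq:dmu}
d\mu_P=r_P(W)\in T^{E_m+\delta}\G,\qquad d\sigma=\sum_{P\text{ outer}}u_P.
\end{equation}
By~\eqref{eq:kirchhoff}, it follows that $\cyc W\in J+T^{E_m+\delta}\G$.

\subsection{Obstruction cochains}
Fix a model with gap $\delta$, and suppose $\cyc W\in J+T^E\G$ for some $E\geq E_m+\delta$. Write the image of $\cyc W$ in $\G/J$ as
\[
\sum_{\lambda\geq E}\sum_\pi T^\lambda w_{\lambda,\pi},
\]
where $\pi$ runs over patterns. The element $w_{\lambda,\pi}\in\Gb^\circ$ has weight $3+\ell(\lambda)$.

\begin{lm}\label{lm:closed}
If $\lambda<E+\delta$, then $\bar dw_{\lambda,\pi}=0$.
\end{lm}
\begin{proof}
By~\eqref{eq:kirchhoff} and~\eqref{eq:dmu}, we can write $r_P(W)=\rho_P+j_P$, where $j_P\in T^{E_m+\delta}J$, and $\rho_P\in T^E\G$ is a sum of basic words outside $J$. It follows that $dJ\subset J+T^{E-E_m}\G$, so $dj_P\in J+T^{E+\delta}\G$. Also $dr_P(W)=[z,\mu_P]\in J$. Hence $d\rho_P\in J+T^{E+\delta}\G$. So the coefficients of $\rho_P$ at exponents below $E+\delta$ are $\bar d$-cycles. By~\ref{M2}, $\bar d$ preserves the sequence of types of an alternating tensor. By~\eqref{eq:kirchhoff}, the part of $w_{\lambda,\pi}$ with a given sequence of types beginning with $P$ is a component of the coefficient of $T^\lambda$ in $\rho_P$.
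\end{proof}

\begin{lm}\label{lm:remove}
Choose any collection of exact cycles $w_{\lambda,\pi}$ with $\lambda<E+\delta$. There is an automorphism $\psi\equiv\Id\pmod{T^{E-E_m}}$ of $\G$ that carries the model to a model with the same $\bar d$, the same gap, and superpotential $W'\equiv W\pmod{T^E}$. In the new model the chosen $w_{\lambda,\pi}$ vanish, and the others with $\lambda<E+\delta$ are unchanged.
\end{lm}
\begin{proof}
For each chosen cycle, write $w_{\lambda,\pi}=\bar d\zeta_{\lambda,\pi}$ with $\zeta_{\lambda,\pi}\in\Gb^\circ$ odd, of pattern $\pi$ and of weight $2+\ell(\lambda)$. Let $|\pi|$ be the length of the pattern, and put
\[
\eta=\sum T^\lambda\zeta_{\lambda,\pi}/|\pi|\in T^E\G,
\]
where we lift by basic words. Then $\eta$ has weight $2$ and is free of $s$. By Lemma~\ref{lm:loss}, $X_\eta\G\subset T^{E-E_m}\G$, so $\psi=\exp X_\eta$ is an automorphism with the stated congruence. Use it to transport $d$, $z$ and the contraction. By~\eqref{eq:necklace}, we have $[d,X_\eta]=X_{d\eta}$, and therefore
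\[
\psi d\psi^{-1}=X_{W'}+\mu\partial_s,\qquad W'=W-\sum_{j\geq1}\frac1{j!}X_\eta^{j-1}(d\eta).
\]
Since $E-E_m\geq\delta$, the gap and $\bar d$ are unchanged, and $W'\equiv W-\bar d\eta\pmod{T^{E+\delta}}$. Finally, $\cyc w_{\lambda,\pi}=|\pi|\,w_{\lambda,\pi}$ by rotation invariance.
\end{proof}

\begin{lm}\label{lm:merge}
Suppose $w=\sum_\pi w_{E,\pi}$ is non-zero, and no non-zero $w_{E,\pi}$ is exact. Then there is a model whose hierarchy has fewer outer sets.
\end{lm}
\begin{proof}
Let $w_{PQ}$ be the part of $w$ that begins with type $P$ and ends with type $Q$. By the K\"unneth formula, its cohomology class $\omega_{PQ}$ lies in $\mathop{*}_PB_P$ and is a combination of words that begin with type $P$ and end with type $Q$. It has weight $3+\ell(E)$. Form the directed graph with an edge $P\to Q$ whenever $\omega_{PQ}\neq0$.

If $w_{E,\pi}\neq0$, then rotation invariance shows that its part with any given rotation of the sequence $\pi$ is non-exact. These parts give a closed directed walk through all the types that occur in $\pi$, and every edge arises in this way. So the connected components of the graph are strongly connected, each $w_{E,\pi}$ involves only one component, and there is at least one edge.

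Extend the hierarchy by $E_{m+1}=E$ and by the partition $\cP_{m+1}$ whose blocks are the unions of the components. Let $\G'$ be the associated algebra. The inclusion of spans of basic words induces a homomorphism $\G\to\G'$ that takes $J$ into $T^{E-E_m}\G'$. Carry $W$, $z$ and $\beta$ along this map. Define $d$ and $\theta$ on $\G'_\Lambda$ by their values on the variables. The curved algebra and contraction identities persist by continuity.

For $P\in\cP_m$, write $r_P(W)=\rho_P+j_P$ as in the proof of Lemma~\ref{lm:closed}. The image of $j_P$ lies in $T^{E+\delta}\G'$. So $d(T^{-E}\mu_P)$ lies in $\G'$ and has residue
\[
\bar r_P=\sum_Q(w_{PQ}-w_{QP}).
\]
The sum of the $\bar r_P$ over a component is zero. Thus $d$ preserves $\G'$, and~\ref{M1}, \ref{M2} and~\ref{M4} hold.

Let $P'\in\cP_{m+1}$ be the union of $P_1,\ldots,P_l\in\cP_m$, with $P_1,\ldots,P_{l-1}$ inner. If $l=1$, then $\Gb'_{P'}=\Gb_{P_1}$. Otherwise,
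\[
\Gb'_{P'}=(\Gb_{P_1}*\cdots*\Gb_{P_l})\langle u_{P_1},\ldots,u_{P_{l-1}}\rangle,\qquad\bar du_{P_h}=\bar r_{P_h}.
\]
Filter this complex by the number of new generators. The first page of the spectral sequence is $(B_{P_1}*\cdots*B_{P_l})\langle u_{P_1},\ldots,u_{P_{l-1}}\rangle$. Its differential sends the new generators to elements of the form~\eqref{eq:flow}, which are strongly free by Proposition~\ref{prop:flow}(a). By Lemma~\ref{lm:shaf}, the cohomology of $\Gb'_{P'}$ is the quotient of $B_{P_1}*\cdots*B_{P_l}$ by these elements. Corollary~\ref{cor:adm} now gives~\ref{M3}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:odd}}\label{ssec:oddproof}
Suppose $(F,d,z)$ has a contraction. Take the hierarchy with $m=0$ and $E_0=\epsilon/2$, and let $W$ be as in Lemma~\ref{lm:W}. The differential of $\Omega H$ kills $\mu_i$, so $d\mu_i\in T^\epsilon F$ by Proposition~\ref{prop:family}. Hence $d$ preserves $\G$ and $\bar du_{\{i\}}=0$. Moreover, $\Gb_{\{i\}}=\Pi_i$. By Lemma~\ref{lm:U}, we obtain a model.

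Choose a model with the least possible number of outer sets, and let $\delta$ be a gap. Suppose $\cyc W\in J+T^E\G$ with $E\geq E_m+\delta$. The $w_{\lambda,\pi}$ with $\lambda<E+\delta$ are cycles by Lemma~\ref{lm:closed}, and we claim they are exact. If not, let $\lambda_0$ be the least exponent at which one is not. By Lemma~\ref{lm:remove}, we can remove all the exact cycles with $\lambda\leq\lambda_0$. Then Lemma~\ref{lm:merge}, with $\lambda_0$ in place of $E$, contradicts the choice of model.

So Lemma~\ref{lm:remove} allows us to replace $E$ by $E+\delta$ without changing $\delta$ or $\bar d$. Iterate, starting from $E=E_m+\delta$. The superpotentials and the compositions of the automorphisms converge. In the limit we have a model with $\cyc W\in J$. By~\eqref{eq:kirchhoff} and~\eqref{eq:dmu}, it satisfies $dJ\subset J$.

The cohomology of $\Gb/\bar J$ is $B=\mathop{*}_PB_P$, which is even. If there are at least two outer sets, then $B$ has center $\R$ by Lemma~\ref{lm:freecenter}. If there is only one, it is not a singleton because $k\geq2$, and the same conclusion follows from~\ref{M3}. Finally,
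\[
\bar J/\bar J_2=\Gb^\circ\otimes Z\otimes\Gb^\circ,
\]
where $Z$ is spanned by the odd elements $u_P$ with $P$ outer and by the even element $\sigma$. Since $\bar d\sigma=\sum u_P$, the cohomology of $Z$ is odd, and hence so is that of $\bar J/\bar J_2$. Proposition~\ref{prop:nocontr} now contradicts~\ref{M4}. \qed

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm1}]
If $L$ were displaceable, then $(F,d,z)$ would have a contraction by Proposition~\ref{prop:family}. This contradicts Proposition~\ref{prop:even} when $n$ is even and Proposition~\ref{prop:odd} when $n$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The real cohomology of an odd sphere or a compact connected Lie group is an exterior algebra on odd generators. That of a closed oriented surface of positive genus is Koszul and generated in degree one. Tensor products of Koszul algebras are Koszul~\cite{PP}. Since $M_i$ is not a rational homology sphere, its cohomology has at least two generators, so it is oddly Koszul. Each $M_i$ is stably parallelizable, so the connected sum is spin.

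Suppose the connected sum embeds as a Lagrangian $L\subset\C^n$. A Hamiltonian diffeomorphism supported in a large ball displaces $L$, and this ball embeds symplectically in a sufficiently large flat torus. This contradicts Theorem~\ref{thm1}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adj} S.~I. Adjan, \emph{Defining relations and algorithmic problems for groups and semigroups}, Proc. Steklov Inst. Math. \textbf{85} (1966).

\bibitem{Ani} D.~J. Anick, \emph{Non-commutative graded algebras and their Hilbert series}, J. Algebra \textbf{78} (1982), 120--140.

\bibitem{Aud} M.~Audin, \emph{Fibr\'es normaux d'immersions en dimension double, points doubles d'immersions lagrangiennes et plongements totalement r\'eels}, Comment. Math. Helv. \textbf{63} (1988), 593--623.

\bibitem{Cho} C.-H. Cho, \emph{On the obstructed Lagrangian Floer theory}, Adv. Math. \textbf{229} (2012), 804--853.

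\bibitem{CHL} C.-H. Cho, H.~Hong, and S.-C. Lau, \emph{Noncommutative homological mirror functor}, Mem. Amer. Math. Soc. \textbf{271} (2021).

\bibitem{Coh61} P.~M. Cohn, \emph{On the embedding of rings in skew fields}, Proc. London Math. Soc. (3) \textbf{11} (1961), 511--530.

\bibitem{Coh95} P.~M. Cohn, \emph{Skew fields: theory of general division rings}, Cambridge University Press, 1995.

\bibitem{Dam} M.~Damian, \emph{On the topology of monotone Lagrangian submanifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015), 237--252.

\bibitem{Dic} W.~Dicks, \emph{On the cohomology of one-relator associative algebras}, J. Algebra \textbf{97} (1985), 79--100.

\bibitem{EEMS} T.~Ekholm, Y.~Eliashberg, E.~Murphy, and I.~Smith, \emph{Constructing exact Lagrangian immersions with few double points}, Geom. Funct. Anal. \textbf{23} (2013), 1772--1803.

\bibitem{EK} J.~D. Evans and J.~K\k{e}dra, \emph{Remarks on monotone Lagrangians in $\C^n$}, Math. Res. Lett. \textbf{21} (2014), 1241--1255.

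\bibitem{Fuk06} K.~Fukaya, \emph{Application of Floer homology of Lagrangian submanifolds to symplectic topology}, Morse theoretic methods in nonlinear analysis and in symplectic topology, Springer, 2006, 231--276.

\bibitem{Fuk10} K.~Fukaya, \emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. \textbf{50} (2010), 521--590.

\bibitem{FOOO} K.~Fukaya, Y.-G. Oh, H.~Ohta, and K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP Studies in Advanced Mathematics, vol.~46, 2009.

\bibitem{Iri} K.~Irie, \emph{Chain level loop bracket and pseudo-holomorphic disks}, J. Topol. \textbf{13} (2020), 870--938.

\bibitem{Kon} M.~Kontsevich, \emph{Formal (non)commutative symplectic geometry}, The Gelfand Mathematical Seminars, 1990--1992, Birkh\"auser, 1993, 173--187.

\bibitem{KS} E.~Kosloff and J.~P. Solomon, \emph{Point-like non-commutative families of bounding cochains}, arXiv preprint, 2025.

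\bibitem{Li1} S.~Li, \emph{The topology of Lagrangian submanifolds via open-closed string topology}, arXiv:2604.08481.

\bibitem{Li2} S.~Li, \emph{Floer theory on based loops and fundamental groups of Lagrangians in $\C^n$}, arXiv:2611.06574.

\bibitem{PP} A.~Polishchuk and L.~Positselski, \emph{Quadratic algebras}, University Lecture Series, vol.~37, American Mathematical Society, 2005.

\bibitem{Pol} L.~Polterovich, \emph{The surgery of Lagrange submanifolds}, Geom. Funct. Anal. \textbf{1} (1991), 198--210.

\bibitem{Smi} I.~Smith, \emph{A symplectic prolegomenon}, Bull. Amer. Math. Soc. \textbf{52} (2015), 415--464.

\bibitem{VdB} M.~Van den Bergh, \emph{Double Poisson algebras}, Trans. Amer. Math. Soc. \textbf{360} (2008), 5711--5769.

\end{thebibliography}
\end{document}
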